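\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sV{{\mathcal V}}
\newcommand\ME{\overline{ME}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Generically hyperbolic manifolds and the movable cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call a projective manifold generically hyperbolic if, on curves moving in covering families, $2g-2$ is at least a positive multiple of the degree. For such a manifold we prove a cone theorem for the $K$-trivial part of the movable cone. We deduce that the manifold is of general type unless it is covered by varieties birational to Calabi--Yau varieties of Picard number one. This reduces Demailly's conjecture, that algebraically hyperbolic varieties are of general type, to the case of those Calabi--Yau varieties, in every dimension. That case remains open. As an application, a Calabi--Yau manifold of Picard number at least two without an almost holomorphic fibration is never algebraically hyperbolic.
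\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Miyaoka \cite{Mi87}, the cotangent bundle of a non-uniruled complex projective manifold $X$ is nef on general complete intersection curves. Peternell \cite{Pe11} showed that it is ample on these curves when $X$ is of general type. He also proposed that any lack of ampleness should be caused by a variety with numerically trivial canonical class. Complete intersection curves are too few to recognize the manifolds of general type, however. Blowing up one point on a manifold with $c_1=0$ already makes the cotangent bundle generically ample \cite[Section 4]{Pe11}.

It is therefore natural to test $\Omega^1_X$ on all covering families of curves. On the general member $C$ of such a family, the positivity of $\Omega^1_X$ is bounded by the geometric genus (Remark \ref{rem:flat}). So we fix an ample divisor $H$ and consider
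$$ e(X,H)=\inf_C \frac{2g(C)-2}{H\cdot C}. $$
We say that $X$ is {\it generically hyperbolic} if $e(X,H)>0$. Manifolds of general type have this property, and one expects that there are no others. This would imply the conjecture, going back to Demailly \cite{De97}, that algebraically hyperbolic varieties are of general type; see also \cite{Ja20}. The difficulty is to construct curves of small genus and large degree when only the canonical class is known.

For surfaces the essential case is the theorem of Bogomolov--Mumford and Mori--Mukai on K3 surfaces \cite{MM83}. In higher dimension, such curves have been obtained from an additional structure. This can be a contraction or a fibration, as for Calabi--Yau threefolds of large Picard number \cite{HW92}, \cite{DF14}, or an infinite automorphism group \cite{BKV20}. Kamenova and Verbitsky \cite{KV17} treat hyperk\"ahler manifolds of Picard number at least three, and those of Picard number two under the SYZ conjecture. The recently announced proof of Kobayashi's ampleness conjecture \cite{OAI26} concerns the absence of entire curves, which is a stronger assumption than algebraic hyperbolicity.

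\vskip .2cm
Here we produce the curves from the N\'eron--Severi lattice alone. Our first result, Theorem \ref{thm:cone}, says that the movable cone of a generically hyperbolic $n$-fold has the form
$$ \ME(X)=\ME(X)_{K_X\geq \eta H}+\sum_{i=1}^r \bR_{\geq 0}\,\alpha_i, \qquad \eta=\frac{e(X,H)}{c(n)}, $$
where the $\alpha_i$ are integral classes with $K_X\cdot\alpha_i=0$ and $H\cdot\alpha_i<1/\eta$. The cone theorems for movable curves of Batyrev, Araujo and Lehmann \cite{Ba92}, \cite{Ar10}, \cite{Le12} describe the $K_X$-negative part of the cone. They give no information on the face $K_X^\perp$, which can be round or irrational. Whenever this face is not rational polyhedral, we obtain covering families of curves whose genus is negligible compared with their degree.

The main result, Theorem \ref{thm:main}, is a version of Peternell's principle for covering families:
\begin{quote}
{\it A generically hyperbolic manifold which is not of general type is covered by generically hyperbolic subvarieties, each birational to a $\bQ$-factorial variety $Y$ with canonical singularities, $K_Y\equiv 0$ and $\rho(Y)=1$.}
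\end{quote}
Thus Demailly's conjecture, in its birational form, is equivalent to its special case for these varieties $Y$. We do not settle that special case, so the conjecture itself is not proved here. We do prove it for all manifolds with $K_X\equiv 0$ and $\rho(X)\geq 2$ which have no almost holomorphic fibration. The proofs use neither the Morrison--Kawamata cone conjecture nor the abundance conjecture, a proof of which has been announced (see \cite{LA26}, \cite{JE26}). The main external ingredients are \cite{BDPP13}, \cite{BCHM10} and Birkar's theorem on effective birationality \cite{Bi23}.

\vskip .2cm
In Section 2 we show that on a generically hyperbolic manifold every big integral divisor which dominates $K_X$ also dominates a fixed multiple of $H$. Section 3 turns this into the cone theorem, which is then applied to the blow-up of a point. In Section 4 we construct the Calabi--Yau subvarieties. The last section contains the applications to algebraic hyperbolicity.

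\section{Generically hyperbolic manifolds}

All varieties are complex, projective and irreducible, unless they are introduced as open subsets or parameter spaces. For $\bR$-divisors we write $A\preceq B$ if $B-A$ is pseudo-effective. By \cite{BDPP13}, the movable cone $\ME(X)$ of a projective manifold is dual to the pseudo-effective cone, and $X$ is non-uniruled if and only if $K_X\succeq 0$. In particular a divisor is big if and only if it is positive on $\ME(X)\setminus\{0\}$. For volumes, multiplier ideals and vanishing theorems we refer to \cite{La04}.

\begin{definition}
Let $X$ be a projective manifold of positive dimension and $H$ a nef and big divisor. Let $e(X,H)$ be the infimum of $(2g(C)-2)/(H\cdot C)$, where $C$ runs through the general members of all covering families of irreducible curves and $g$ is the geometric genus. We call $X$ {\it generically hyperbolic} if $e(X,H)>0$.
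\end{definition}

Any two nef and big divisors satisfy $H'\preceq aH$ for some $a>0$. Hence the condition depends neither on $H$ nor on the smooth birational model. We apply it to singular varieties by passing to a resolution.

\begin{remark}\label{rem:flat}
Let $f:C\to X$ be the normalization of a general member of a covering family, of genus $g\geq 1$. The normal sheaf of $f$ is generically generated by sections, so the kernel of $f^*\Omega^1_X\to K_C$ embeds into a trivial bundle. Every subsheaf of $f^*\Omega^1_X$ therefore has degree at most $2g-2$. In particular $K_X\cdot C\leq 2g-2$, and manifolds of general type are generically hyperbolic.

If $K_X\succeq 0$, then every quotient of $f^*\Omega^1_X$ has degree at least $-(2g-2)$. So if moreover $e(X,H)=0$, there are covering families along which all slopes of $\Omega^1_X$ are arbitrarily small compared with the degree.
\end{remark}

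\begin{lemma}\label{lem:basic}
Let $X$ be a generically hyperbolic manifold.
\begin{enumerate}
\item $K_X$ is pseudo-effective.
\item There is a countable union $S$ of proper subvarieties such that every positive-dimensional subvariety $V\not\subset S$ is generically hyperbolic.
\item If $\dim X\leq 2$, then $X$ is of general type.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $X$ is not uniruled.

(2) Let $H$ be ample. The irreducible curves in $X$ fall into countably many irreducible families on which degree and geometric genus are constant. Let $S$ be the union of the closures of the loci swept out by the non-covering families. Every curve $C\not\subset S$ satisfies $2g(C)-2\geq e(X,H)\,H\cdot C$. This applies to the very general member of any covering family on $V$.

(3) The case of curves is clear. By classification and \cite{MM83}, a surface which is not of general type is covered by curves of genus at most one, or is birational to an abelian surface. On an abelian surface, take the translates of the image of a fixed curve under multiplication by $k$. Their ratio $(2g-2)/\deg$ is $O(k^{-2})$.
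\end{proof}

We use the following special case of \cite[Theorem 1.3]{Bi23}.

\begin{theorem}[Birkar]\label{thm:birkar}
For every $n$ there is a positive integer $m=m(n)$ with the following property. Let $X$ be a projective manifold of dimension $n$ and $N$ a big integral divisor with $0\preceq K_X\preceq N$. Then $|mN|$ defines a birational map. In particular $\vol(N)\geq m^{-n}$.
\end{theorem}

The volume of $N$ may be very large, and we need a bounded multiple of $N$ whose moving part accounts for a definite share of it.

\begin{lemma}\label{lem:noether}
In the situation of Theorem \ref{thm:birkar},
$$ h^0\bigl(X,K_X+(1+nm)N\bigr)\geq \vol(N)/n^n. $$
\end{lemma}

\begin{proof}
Let $0\leq r<\vol(N)/n^n$ be an integer and let $x_1,\ldots,x_r$ be arbitrary distinct points. It suffices to find a non-zero section vanishing at all $x_i$.

Choose an ample $\bQ$-divisor $A$ with $\vol(N-A)>rn^n$. Counting conditions gives an effective $\bQ$-divisor $\Delta\sim_\bQ N-A$ of multiplicity at least $n$ at every $x_i$. Pick a point $x$ outside $\Delta$ and outside the base locus of $|mN|$, at which $|mN|$ defines an immersion. Let $M_1,\ldots,M_\ell$, with $\ell>n$, be general members of $|mN|$ through $x$, and set
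$$ \sJ=\sJ\Bigl(X,\Delta+\frac n\ell\sum M_j\Bigr). $$
Near $x$ this multiplier ideal is the maximal ideal of $x$. Moreover, it vanishes at every $x_i$. By Nadel's vanishing theorem, every section of $K_X+(1+nm)N$ on the subscheme defined by $\sJ$ extends to $X$. We extend one which is non-zero at $x$ and zero on the other connected components.
\end{proof}

\begin{proposition}\label{prop:ineq}
For every $n$ there is a constant $c_0=c_0(n)>0$ with the following property. Let $X$ be a generically hyperbolic manifold of dimension $n$, let $H$ be nef and big, and let $N$ be a big integral divisor with $K_X\preceq N$. Then
$$ e(X,H)\,H\preceq c_0N. $$
\end{proposition}

\begin{proof}
Put $e=e(X,H)$ and $L=K_X+(1+(n+1)m)N$. By Theorem \ref{thm:birkar} and Lemma \ref{lem:noether}, $|L|$ defines a birational map and $h^0(L)\geq \vol(N)/n^n$. Let $\mu:X'\to X$ be a smooth model on which the moving part $M$ of $\mu^*|L|$ is base point free, and let $d=M^n$. The degree of a non-degenerate variety exceeds its codimension, so $h^0(L)\leq d+n\leq(n+1)d$. With $c_1=2+(n+1)m$ we obtain
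\begin{equation}\label{eq:M}
\vol(N)\leq (n+1)n^n d, \qquad \mu_*M\preceq c_1N.
\end{equation}

Let $C\subset X'$ be the intersection of $n-1$ general members of $|M|$. It is smooth and irreducible and moves in a covering family, so its genus $g$ is at least $2$. Applying the Kawamata--Viehweg theorem on the successive intersections, we see that
$$ H^0(X',K_{X'}+nM)\to H^0(C,K_C+M|_C) $$
is surjective. The target has dimension $g-1+d>0$. Hence $K_{X'}+nM$ is effective, and $G=K_{X'}+(n+1)M$ defines a birational map. The degree bound for its image gives
$$ g-1\leq h^0(G)\leq \vol(G)+n. $$
Furthermore $\vol(G)\leq\vol(\mu_*G)\leq(1+(n+1)c_1)^n\vol(N)$. By (\ref{eq:M}) we conclude that $2g-2\leq c_2d$, with $c_2$ depending only on $n$. Thus
$$ \mu^*H\cdot M^{n-1}\leq \frac{c_2}{e}\,M^n. $$
By Siu's criterion \cite[Theorem 2.2.15]{La04}, a difference $F_1-F_2$ of nef divisors is big if $F_1^n>nF_1^{n-1}\cdot F_2$. So $tM-\mu^*H$ is big for every $t>nc_2/e$. Pushing forward to $X$ and using (\ref{eq:M}) gives $eH\preceq nc_1c_2N$.
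\end{proof}

\section{The movable cone}

We call a class $\alpha\in N_1(X)$ {\it integral} if $D\cdot\alpha\in\bZ$ for every integral divisor $D$. We write $\ME(X)_{K_X\geq\eta H}$ for the part of the movable cone on which $K_X-\eta H$ is non-negative.

\begin{theorem}\label{thm:cone}
Let $X$ be a generically hyperbolic manifold of dimension $n$ and $H$ an ample divisor. Put $\eta=e(X,H)/c(n)$, where $c(n)=2c_0(n)$. Then there are finitely many non-zero integral classes $\alpha_1,\ldots,\alpha_r\in\ME(X)$, $r\geq 0$, such that
$$ \ME(X)=\ME(X)_{K_X\geq \eta H}+\sum_{i=1}^r\bR_{\geq0}\,\alpha_i, \qquad K_X\cdot\alpha_i=0, \qquad H\cdot\alpha_i<1/\eta. $$
For each $i$, the pseudo-effective classes in the hyperplane $\alpha_i^\perp\subset N^1(X)$ form a cone with non-empty interior in $\alpha_i^\perp$.
\end{theorem}

As for Mori's cone theorem (see \cite[Chapter 3]{KM98}), the proof starts with a rationality statement with bounded denominators.

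\begin{proof}
Consider the compact convex set $\Pi$ and its relatively open subset $\Pi^\circ$,
$$ \Pi=\{\alpha\in\ME(X) : H\cdot\alpha=1\},\qquad \Pi^\circ=\{\alpha\in\Pi : K_X\cdot\alpha<\eta\}. $$
If $D$ is a big integral divisor, then Proposition \ref{prop:ineq} gives $2\eta H\preceq K_X+D$. Hence
\begin{equation}\label{eq:gap}
D\cdot\alpha>\eta\quad\text{for all big integral } D \text{ and all }\alpha\in\Pi^\circ.
\end{equation}
For $\xi\in N^1(X)$ let $t(\xi)$ be the minimum of $\xi$ on $\Pi$.

\vskip .2cm\noindent
{\it Step 1. If $D$ is integral and $t(D)$ is attained at a point of $\Pi^\circ$, then $t(D)$ is rational with denominator less than $1/\eta$.}

Otherwise there are integers $a>0$ and $b$ with $0<a\,t(D)-b\leq\eta$. The divisor $aD-bH$ is positive on $\Pi$, hence big. At the given point it violates (\ref{eq:gap}).

\vskip .2cm\noindent
{\it Step 2. Only finitely many exposed points of $\Pi$ lie in $\Pi^\circ$, and they are rational.}

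Let $v\in\Pi^\circ$ be exposed, so that some $\xi\in N^1(X)$ attains its minimum on $\Pi$ only at $v$. Choose integral divisors $D_j$ with $D_j/j\to\xi$, and let $B$ be any integral divisor. Let $v_j$ and $w_j$ be points of $\Pi$ at which $D_j$ and $D_j+B$ attain their minima. Then
$$ B\cdot w_j\leq t(D_j+B)-t(D_j)\leq B\cdot v_j. $$
Both $v_j$ and $w_j$ converge to $v$, so they lie in $\Pi^\circ$ for large $j$. By Step 1 the middle term then belongs to $\frac1{Q}\bZ$, where $Q=\lceil 1/\eta\rceil!$. In the limit we get $B\cdot v\in\frac1Q\bZ$. Thus $Qv$ is an integral class. As $\Pi$ is bounded, the claim follows.

\vskip .2cm\noindent
{\it Step 3.} Let $\Sigma$ be the finite set found in Step 2. By Straszewicz's theorem \cite[Theorem 18.6]{Ro70}, every extreme point of $\Pi$ is a limit of exposed points. So $\Sigma$ contains all extreme points lying in $\Pi^\circ$, and $\Pi$ is the convex hull of $\Sigma\cup(\Pi\setminus\Pi^\circ)$.

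Fix $v\in\Sigma$. Let $U_v\subset N^1(X)$ be the set of classes whose value at $v$ is smaller than all their values on the compact set $(\Sigma\setminus\{v\})\cup(\Pi\setminus\Pi^\circ)$. This is an open cone, and it is non-empty because $v$ is exposed. For $\xi\in U_v$ we have $t(\xi)=\xi\cdot v$. Therefore the linear projection $\xi\mapsto\xi-(\xi\cdot v)H$ maps $U_v$ onto an open subset of $v^\perp$ consisting of pseudo-effective classes.

Since $v$ is rational and $H\cdot v=1$, the values of $v$ on integral divisors form a group $\frac1q\bZ$ with $q$ a positive integer. Choose integral divisors $B$ and $D$ with $B\cdot v=1/q$ and $D\in U_v$. For large $j$ the divisor $jqD+B$ lies in $U_v$, and its value at $v$ has denominator $q$. Step 1 gives $q<1/\eta$. So the integral class $\alpha=qv$ satisfies $H\cdot\alpha<1/\eta$ and
$$ 0\leq K_X\cdot\alpha<q\eta<1. $$
Hence $K_X\cdot\alpha=0$. The classes obtained in this way from the points of $\Sigma$ are the $\alpha_i$.
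\end{proof}

\begin{corollary}\label{cor:round}
Let $X$ be a non-uniruled projective manifold such that $\ME(X)\cap K_X^\perp$ is not rational polyhedral. Then $X$ carries a sequence of covering families of curves $C_j$ with $(2g(C_j)-2)/\deg C_j\to0$.
\end{corollary}

Generic hyperbolicity is a birational property, so Theorem \ref{thm:cone} also holds on every blow-up of $X$. To make use of this we recall the divisorial Zariski decomposition $D=D^++D^-$ of a pseudo-effective $\bR$-divisor \cite[Chapter III]{Na04}, \cite{Bo04}.

The negative part $D^-$ is effective and depends only on the numerical class of $D$. It is homogeneous and subadditive in $D$, and it equals $\lim_{\epsilon\downarrow0}(D+\epsilon H)^-$. Its components are linearly independent in $N^1(X)$. It vanishes for nef $D$. For effective $D$ we have $D^-\leq D$, with equality if $D$ is exceptional for a birational morphism. The class of the positive part $D^+$ lies in the closed cone generated by linear systems without fixed components.

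We shall use the following consequence:
\begin{equation}\label{eq:rigid}
\text{if } D^+\equiv0 \text{ and } 0\preceq D_1\preceq D, \text{ then } D_1^+\equiv 0 \text{ and } D_1^-\leq D^-.
\end{equation}
Indeed, put $D_2=D-D_1$. The three pseudo-effective divisors $D_1^+$, $D_2^+$ and $D_1^-+D_2^--D^-$ have numerically trivial sum. So each is numerically trivial, and the last one, being effective, is zero.

\begin{proposition}\label{prop:point}
Let $X$ be a generically hyperbolic manifold of dimension $n\geq2$, and let $D$ be a $\bQ$-divisor with $K_X\preceq D$ and $D^+\not\equiv0$. Let $\pi:\hat X\to X$ be the blow-up of any point, with exceptional divisor $E$. Then $\pi^*D-\tau E$ is pseudo-effective for some $\tau>0$.
\end{proposition}

\begin{proof}
Let $H$ be ample. Suppose that $|B|$ has no fixed components, and let $M$ be its moving part on a resolution $\mu$ of the base locus. For $s>0$ we have
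$$ \vol(H+sB)\geq(\mu^*H+sM)^n\geq ns\,B\cdot H^{n-1}. $$
By continuity,
$$ \vol(H+jD)\geq\vol(H+jD^+)\geq nj\,D^+\cdot H^{n-1}, $$
which tends to infinity with $j$. Counting conditions shows that $\pi^*(H+jD)-s_jE$ is pseudo-effective for $s_j=\vol(H+jD)^{1/n}$.

Now let $\beta\in\ME(\hat X)$ satisfy $\pi^*D\cdot\beta=0$. Then $0\leq s_jE\cdot\beta\leq\pi^*H\cdot\beta$ for all $j$, so $E\cdot\beta=0$. Also $\pi^*K_X\cdot\beta=0$, because $0\preceq K_X\preceq D$. Hence $K_{\hat X}\cdot\beta=0$.

We apply Theorem \ref{thm:cone} to $\hat X$ and an ample divisor $\hat H$. By what we have just seen, $\pi^*D$ is positive on the non-zero classes of $\ME(\hat X)_{K_{\hat X}\geq\eta\hat H}$. By compactness, so is $\pi^*D-\tau E$ for small $\tau>0$. For the remaining generators,
$$ 0=K_{\hat X}\cdot\alpha_i=\pi^*K_X\cdot\alpha_i+(n-1)E\cdot\alpha_i. $$
Both terms are non-negative, so $E\cdot\alpha_i=0$. Thus $\pi^*D-\tau E$ is non-negative on all of $\ME(\hat X)$.
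\end{proof}

\section{The Calabi--Yau subvarieties}

If the divisor $D$ of Proposition \ref{prop:point} is not big, then $D+\epsilon H$ has small volume and yet has members of large multiplicity at a general point. We show that this forces the existence of a subvariety which is not of general type.

The argument combines two known methods. One is differentiation in the parameter direction, due to Ein, K\"uchle and Lazarsfeld \cite{EKL95}. The other is the comparison of volumes on log canonical centres, used by Tsuji, Hacon--McKernan \cite{HM06} and Takayama \cite{Ta06}. Varieties in which all proper subvarieties through a very general point are of general type also play a central role in the recent work on non-vanishing, see \cite[Theorem 10.1]{JE26}.

We need Kawamata's subadjunction \cite{Ka98} in the following form, which follows from \cite[Theorem 1.1]{FH23}.

\begin{theorem}\label{thm:subadj}
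Let $Y$ be a normal projective variety and $\Gamma$ an effective $\bQ$-divisor such that $K_Y+\Gamma$ is $\bQ$-Cartier. Let $V$ be a subvariety such that $(Y,\Gamma)$ is log canonical at the generic point of $V$ and has $V$ as a log canonical centre. Let $V^\nu$ be the normalization and $A$ an ample $\bQ$-divisor on $Y$. Then
$$ (K_Y+\Gamma+A)|_{V^\nu}\sim_\bR K_{V^\nu}+\Theta \quad\text{with } \Theta\geq0. $$
\end{theorem}

For a subvariety $V\subset X$ we denote by $V'$ a resolution. Divisors on $X$ are pulled back to $V'$ without change of notation.

\begin{proposition}\label{prop:sub}
Let $X$ be a non-uniruled projective manifold of dimension $n$ and $P$ a nef integral divisor. Let $D$ be a $\bQ$-divisor which is not big and satisfies $K_X+P\preceq D$. Assume that for the blow-up $\pi$ of any point, $\pi^*D-\tau E$ is pseudo-effective for some $\tau>0$. Then for every countable union $S$ of proper subvarieties there is a subvariety $V\not\subset S$ with $0<\dim V<n$ such that $K_{V'}+P$ is not big.
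\end{proposition}

\begin{proof}
We enlarge $S$ so that it contains all rational curves of $X$. Then $K_{V'}\succeq0$ for all $V\not\subset S$.

\vskip .2cm\noindent
{\it Step 1: ample models.} Let $H$ be very ample. For each rational $\epsilon\in(0,1]$ choose an effective $G_\epsilon\sim_\bQ D-K_X+\epsilon H$. Its multiplicity at any point is at most $G_\epsilon\cdot H^{n-1}$, which is bounded. So there is a rational $t\in(0,1)$, independent of $\epsilon$, such that $(X,tG_\epsilon)$ is klt. Put
$$ L=L_\epsilon=K_X+tG_\epsilon\sim_\bQ(1-t)K_X+tD+t\epsilon H. $$
The divisors $L$, $L-tD$ and $L-tP$ are big. Since $L\preceq D+t\epsilon H$, the volume of $L$ tends to zero with $\epsilon$.

By \cite{BCHM10} the pair $(X,tG_\epsilon)$ has a log canonical model $(Y,B)$. The divisor $A=K_Y+B$ is ample and $A^n=\vol(L)$. On a common resolution, with morphisms $p$ to $X$ and $q$ to $Y$, we have $p^*L=q^*A+F$, where $F=(p^*L)^-$. Choose an effective $G'\sim_\bQ L-tP$. As $P$ is nef, subadditivity gives $F\leq p^*G'$. Hence
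\begin{equation}\label{eq:P}
q^*A-t\,p^*P\sim_\bQ p^*G'-F\geq0.
\end{equation}
We identify $X$ and $Y$ along a dense open set $X^\circ$ over which $p$ and $q$ are isomorphisms and which meets neither $G_\epsilon$ nor $G'$.

Let $k$ be so divisible that $kL$ is integral and $kA$ is very ample. Put $W=H^0(Y,kA)=H^0(X,kL)$, and let $W_a(x)\subset W$ be the space of sections vanishing to order at least $a$ at $x$. There is a dense open set $U=U_{\epsilon,k}\subset X^\circ$ over which all $W_a(x)$ have constant dimension. They form subbundles $W_a$ of the trivial bundle with fibre $W$.

Choose a point $x_0$ lying in all the countably many sets $U_{\epsilon,k}$, and apply the hypothesis at $x_0$. Since $L_\epsilon$ is big and $tD\preceq L_\epsilon$, there is a rational $\tau\in(0,1]$, {\it independent of $\epsilon$}, such that $\pi^*L_\epsilon-\tau E$ is big. Put $\kappa=(2n+2)/\tau$. For given $\epsilon$ we fix $k$ large and divisible, and let $b=\lfloor k\tau/(n+1)\rfloor$. Then
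$$ W_{(n+1)b}\neq0 \qquad\text{and}\qquad k/b\leq\kappa. $$

\vskip .2cm\noindent
{\it Step 2: a base component of large multiplicity.} Let $Z_a\subset U\times Y$ be the set of pairs $(x,y)$ such that all sections in $W_a(x)$ vanish at $y$. The closed sets
$$ Z_b\subset Z_{2b}\subset\ldots\subset Z_{(n+1)b}\neq U\times Y $$
contain the diagonal of $U$. Choose an increasing chain of irreducible components of these sets, starting with one that contains the diagonal. Their dimensions lie between $n$ and $2n-1$, so two consecutive ones coincide. We obtain a common component $\sV$ of $Z_a$ and $Z_{a+b}$, for some $a\leq nb$. It dominates $Y$, because it contains the diagonal.

Let $s(x,y)$ be a local holomorphic section of $W_{a+b}$, viewed as a family of sections of $kA$ depending on $x$. It vanishes to order at least $a+b$ along the diagonal. Hence its derivatives of order at most $b$ with respect to $x$ are sections of $W_a$, and so they vanish on $\sV$.

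Choose a very general point $(x,y)\in\sV$. Then $y\in U\setminus S$, no other component of $Z_{a+b}$ passes through $(x,y)$, and $\sV$ is smooth and submersive over $Y$ at this point. By the last property, the $x$-directions span the normal space of $\sV$. Taylor expansion in these directions shows that every $s$ as above vanishes to order greater than $b$ along $\sV$ near $(x,y)$.

Let $V\subset Y$ be a component through $y$ of the fibre of $\sV$ over $x$, and let $d=\dim V$. Then $V$ is a component of the base locus of the non-empty linear system $\Lambda=|W_{a+b}(x)|$, and every member of $\Lambda$ has multiplicity at least $b$ along $V$. In particular $d<n$.

\vskip .2cm\noindent
{\it Step 3: the degree of $V$.} The intersection of $n-d$ general members of $\Lambda$ has $V$ as a proper component, with multiplicity at least $b^{n-d}$. The refined B\'ezout theorem \cite[Section 12.3]{Fu98}, in the embedding given by $kA$, yields $b^{n-d}(kA)^d\cdot V\leq(kA)^n$. Thus
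\begin{equation}\label{eq:bezout}
A^d\cdot V\leq\kappa^n\vol(L_\epsilon).
\end{equation}
For small $\epsilon$ the right hand side is less than $1$, so $V$ is not a point.

\vskip .2cm\noindent
{\it Step 4: the canonical class of $V$.} At the generic point of $V$, the variety $Y$ is smooth and $B$ is zero. Let $\lambda$ be the log canonical threshold of the base ideal of $\Lambda$ at this point. Then $\lambda\leq n/b$. Let $\Delta$ be $\lambda$ times the average of many general members of $\Lambda$. The pair $(Y,B+\Delta)$ is log canonical at the generic point of $V$, with centre $V$. Moreover $\Delta\sim_\bQ\lambda kA$ and $\lambda k\leq n\kappa$. Theorem \ref{thm:subadj} gives
$$ (2+\lambda k)A|_{V^\nu}\sim_\bR K_{V^\nu}+\Theta,\qquad\Theta\geq0. $$

We now also write $V$ for the strict transform in $X$. It is not contained in $S$. Choose the resolution $V'$ so that it maps to the common resolution of $X$ and $Y$. Since $y\in X^\circ$, the effective divisor in (\ref{eq:P}) restricts to $V'$, and $P\preceq t^{-1}A$ on $V'$. Pushing sections forward to $V^\nu$ and using (\ref{eq:bezout}), we get
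$$ \vol(K_{V'}+P)\leq(2+n\kappa+t^{-1})^d\,A^d\cdot V\leq(2+n\kappa+t^{-1})^n\kappa^n\vol(L_\epsilon). $$
The numbers $\kappa$ and $t$ do not depend on $\epsilon$. So for small $\epsilon$ this volume is less than $m(d)^{-d}$, whatever the value of $d\in\{1,\ldots,n-1\}$. By Theorem \ref{thm:birkar}, $K_{V'}+P$ is not big.
\end{proof}

We can now prove the main theorem. The statement in the introduction is the case $P=0$.

\begin{theorem}\label{thm:main}
Let $X$ be a generically hyperbolic manifold and $P$ a nef integral divisor such that $K_X+P$ is not big. Let $S$ be any countable union of proper subvarieties of $X$. Then there is a subvariety $V\not\subset S$, possibly $X$ itself, such that
\begin{enumerate}
\item $V$ is generically hyperbolic, $\dim V\geq3$ and $P|_V\equiv0$;
\item $V$ is birational to a $\bQ$-factorial variety $Y$ with canonical singularities, $K_Y\equiv0$ and $\rho(Y)=1$.
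\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $S$ contains the set of Lemma \ref{lem:basic}(2). Among the positive-dimensional subvarieties $V\not\subset S$ for which $K_{V'}+P$ is not big, choose one of minimal dimension. It is generically hyperbolic and not of general type, so $\dim V\geq3$ by Lemma \ref{lem:basic}(3). We replace $X$ by $V'$, and $S$ by the union of its preimage and the exceptional locus. By minimality, Propositions \ref{prop:point} and \ref{prop:sub} together show that
\begin{equation}\label{eq:allrigid}
D^+\equiv0 \quad\text{for every $\bQ$-divisor $D\succeq K_X+P$ which is not big.}
\end{equation}
Take first $D=K_X+P$. Then (\ref{eq:rigid}) gives $P=P^+\equiv0$. This proves (1).

As $K_X$ is not big, it vanishes on a non-zero movable class. So $r\geq1$ in Theorem \ref{thm:cone}. Let $\Phi$ be the cone of pseudo-effective classes in the rational hyperplane $\alpha_1^\perp$. It contains $K_X$ and has non-empty interior in $\alpha_1^\perp$. Choose a $\bQ$-divisor $D'$ in this interior. Then $D=K_X+D'$ lies in the interior too, and $D\equiv D^-$ by (\ref{eq:allrigid}).

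Let $E_1,\ldots,E_s$ be the components of $D^-$. They are linearly independent and lie in $\alpha_1^\perp$. Every class in $\Phi$ is dominated by a multiple of $D$. By (\ref{eq:rigid}) it is therefore a non-negative combination of the $E_i$. Consequently
$$ s=\rho(X)-1, \qquad K_X\equiv\sum b_iE_i \quad\text{with } b_i\geq0. $$
Also by (\ref{eq:rigid}), every effective divisor supported on the $E_i$ is its own negative part.

Choose a rational $\delta>0$ such that $(X,\delta\sum E_i)$ is klt. For $H$ ample and $\epsilon>0$ small and rational, all $E_i$ occur in the negative part of the big divisor
$$ K_X+\delta\sum E_i+\epsilon H. $$
Represent $\epsilon H$ by a general effective $\bQ$-divisor. By \cite{BCHM10} the resulting klt pair has a $\bQ$-factorial minimal model $X\dashrightarrow Y$. This birational contraction contracts every component of the negative part, hence all $E_i$. It follows that $\rho(Y)=1$ and $K_Y\equiv0$.

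Finally let $\tilde Y\to Y$ be a resolution. Write $K_{\tilde Y}\equiv F_1-F_2$, where $F_1$ and $F_2$ are the positive and negative parts of the discrepancy divisor. Since $\tilde Y$ is not uniruled, $F_2\preceq F_1$. Both divisors are exceptional, so (\ref{eq:rigid}) gives $F_2\leq F_1$. They have no common component, hence $F_2=0$ and $Y$ is canonical.
\end{proof}

\section{Algebraic hyperbolicity}

Let $X$ be a projective variety, $H$ an ample divisor and $Z\subsetneq X$ a closed subset. Following Demailly \cite{De97}, $X$ is {\it algebraically hyperbolic modulo $Z$} if there is an $\epsilon>0$ with
$$ 2g(C)-2\geq\epsilon\,H\cdot C $$
for all irreducible curves $C\not\subset Z$. It is {\it algebraically hyperbolic} if this holds with $Z=\emptyset$, and {\it pseudo algebraically hyperbolic} if it holds for some $Z$. The last property is birationally invariant. It passes to subvarieties not contained in $Z$, and it implies generic hyperbolicity.

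\begin{corollary}\label{cor:equiv}
For every $n$ the following statements are equivalent.
\begin{enumerate}
\item Every pseudo algebraically hyperbolic variety of dimension at most $n$ is of general type.
\item No $\bQ$-factorial variety $Y$ with canonical singularities, $K_Y\equiv0$, $\rho(Y)=1$ and $3\leq\dim Y\leq n$ is pseudo algebraically hyperbolic.
\end{enumerate}
The same equivalence holds with ``generically hyperbolic'' in both statements.
\end{corollary}

\begin{proof}
Clearly (1) implies (2). Given a counterexample to (1), apply Theorem \ref{thm:main} to a resolution, with $P=0$ and with $S$ containing $Z$. The resulting $Y$ is a counterexample to (2).
\end{proof}

For manifolds with trivial canonical class we obtain a statement with no open case as a hypothesis. Recall that a dominant rational map is {\it almost holomorphic} if it is holomorphic and proper over a dense open subset of the target.

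\begin{theorem}\label{thm:CY}
Let $X$ be a projective manifold of dimension $n$ with $K_X\equiv0$ and $\rho(X)\geq2$. Suppose that one of the following conditions holds.
\begin{enumerate}
\item The nef cone of $X$ is not rational polyhedral.
\item $X$ has no almost holomorphic fibration whose general fibre has dimension $d$ with $3\leq d<n$.
\item $X$ is an irreducible holomorphic symplectic manifold.
\end{enumerate}
Then $X$ is not algebraically hyperbolic.
\end{theorem}

\begin{proof}
Assume that $X$ is algebraically hyperbolic. Then it contains no rational curve. If $F$ is an effective divisor, the log cone theorem for $(X,\delta F)$, with $\delta$ small, shows that $F$ is nef. So the nef cone is the dual of $\ME(X)$. It is rational polyhedral by Theorem \ref{thm:cone}, and (1) fails.

Since $\rho(X)\geq2$, the boundary of the nef cone contains an integral divisor $P\not\equiv0$, and $P$ is not big. Let $f:X\dashrightarrow T$ be its nef reduction \cite{B+02}. This is an almost holomorphic fibration such that $P$ is numerically trivial on the general fibre, and every $P$-trivial curve through a very general point is contracted. We have $\dim T>0$ because $P\not\equiv0$. By Theorem \ref{thm:main}, some $P$-trivial subvariety of dimension at least $3$ passes through a very general point. It lies in a fibre of $f$, so (2) fails.

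In case (3), a nef divisor whose nef reduction has positive-dimensional fibres is semi-ample \cite{Ma08}. The general fibre of the associated fibration is an abelian variety up to finite \'etale cover \cite{Ma99}, which contradicts algebraic hyperbolicity.
\end{proof}

Case (3) recovers the theorem of \cite{KV17} without appeal to the SYZ conjecture. The proof also shows that $X$ is not algebraically hyperbolic if $D^n\neq0$ for all divisors $D\not\equiv0$. In that situation there is no fibration from which curves could be obtained, and the proof needs no automorphisms.

The inequality of Section 2 has a consequence for subvarieties of general type as well. Demailly's bound for curves extends to them.

\begin{corollary}
Let $X$ be algebraically hyperbolic modulo $Z$, with constant $\epsilon$ relative to $H$. Then every subvariety $V\not\subset Z$ of general type and of dimension $d>0$ satisfies
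$$ \vol(K_{V'})\geq\bigl(\epsilon/c_0(d)\bigr)^d\,H^d\cdot V. $$
In particular, those of bounded canonical volume form a bounded family.
\end{corollary}

\begin{proof}
We have $e(V',H)\geq\epsilon$. Apply Proposition \ref{prop:ineq} on $V'$ with $N=K_{V'}$.
\end{proof}

Our curves come from big integral divisors which are very small on a movable class of small canonical degree. When the Picard number is one, the lattice provides no such divisors. By Corollary \ref{cor:equiv}, the characterization of manifolds of general type by covering families now depends on the following question alone.

\begin{problem}
Let $Y$ be a $\bQ$-factorial projective variety with canonical singularities, $K_Y\equiv0$ and $\rho(Y)=1$. Does $Y$ carry covering families of curves $C_j$ with $(2g(C_j)-2)/\deg C_j\to0$?
\end{problem}

\end{document}
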